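\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main_theorem}{Theorem A}
\newtheorem*{second_theorem}{Theorem B}
\newtheorem*{corollary}{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Congruence of Three-Manifolds Is Decidable for Large Modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freedman used a complexity conjecture to study links up to $\pm 1/4r$ surgeries on unknots, a relation which seemed to leave no geometry behind. We study the relation generated by $\pm 1/m$ surgeries on arbitrary knots, Lackenby's congruence modulo $m$, with no unproved hypothesis. For every $m$ beyond an absolute constant, we classify compact oriented $3$-manifolds with empty or toral boundary up to congruence. The relation is decidable. Congruent manifolds are joined by surgeries which hardly raise the volume. A hyperbolic manifold with no geodesic shorter than $C/m$ is the only such manifold in its class, and it minimizes volume there.
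\end{abstract}

\maketitle

\section{Introduction}

This paper solves the word problem for a move on $3$-manifolds. Fix an integer $m$, cut a manifold along an embedded torus, and glue it back by the $m$-th power of a Dehn twist. The equivalence relation so generated is \emph{congruence modulo $m$}. Fox \cite{Fox} studied its ancestor for knots in 1958. Lackenby \cite{Lackenby} defined it as the Kirby calculus with framings read modulo $m$, and Gilmer \cite{Gilmer} identified this with the surgery description used below. The literature offers a good supply of obstructions: Alexander polynomials, quantum invariants, cohomology rings, and the Burnside groups of D\k{a}bkowski and Przytycki \cite{DP}. These separate many examples, but they have not given a classification.

The same move is the subject of Freedman's experiment with complexity axioms \cite{Freedman}, continued with Cui and Wang \cite{CFW}. Performed on unknots with $m=4r$, it preserves the Jones polynomial at $e^{2\pi i/r}$. From $P^{\#P}\neq NP$ Freedman deduced that short sequences of moves cannot make every link thin. Two impressions accompany his argument. One is that the move destroys so much geometry that ordinary methods have nothing to hold on to. The other is that dimension three should nevertheless be free of the non-recursively rough landscapes found in high dimensions by Nabutovsky \cite{Nabutovsky}. For congruence with a large modulus, Theorem A below corrects the first impression and confirms the second.

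Our model is the theorem of Novikov and Adian \cite{NA}. When a large odd exponent is imposed on a free group, words without high powers survive and the word problem remains solvable. Here volume plays the part of word length, and a very short geodesic plays the part of a high power. The starting observation, used for instance by Cooper and Lackenby \cite{CL}, is that of two distant slopes at least one is long. We turn it into a peak reduction in the manner of Whitehead \cite{Whitehead}. The main difficulty comes from surgeries which barely change the volume, since an unbounded number of them may be performed at once.

\section{Theorem A}

A \emph{manifold} is a compact, connected, oriented $3$-manifold whose boundary is a possibly empty union of tori. The tori are numbered and parametrized, as they are for the exterior of an ordered, oriented, framed link. We identify manifolds related by a homeomorphism which preserves the orientation and, up to isotopy, the parametrizations. A manifold is \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume. In general, $\vol M$ is the sum of the volumes of the hyperbolic pieces in the geometric decomposition of $M$, and $M$ is a \emph{graph manifold} if $\vol M=0$. Closed geodesics are always primitive.

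An \emph{$m$-twist} is a $\pm1/m$ surgery on a knot in the interior of $M$, with respect to any framing. Equivalently, it is a regluing along an embedded torus by the $\pm m$-th power of a Dehn twist. Two manifolds are \emph{congruent modulo $m$} if they are joined by a sequence of $m$-twists.

\begin{main_theorem}
There are absolute constants $m_0$ and $C$ such that the following hold for every $m\geq m_0$.
\begin{enumerate}
\item There is an algorithm which decides whether two triangulated manifolds are congruent modulo $m$.
\item Congruent manifolds $M$ and $M'$ are joined by a sequence of $m$-twists in which no manifold has volume greater than
\[ (1+C/m)\max(\vol M,\vol M'). \]
\item Let $M$ be a graph manifold, or a hyperbolic manifold with no closed geodesic shorter than $C/m$. If $M'$ is congruent to $M$, then $\vol M'\geq\vol M$. If moreover $M'$ is hyperbolic, then either it is orientation-preservingly isometric to $M$, or it has larger volume and contains a closed geodesic shorter than $1/m$.
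\end{enumerate}
\end{main_theorem}

All three parts come from a normal form, Theorem B in Section \ref{peaks}. By (1), the size of a smallest sequence of twists joining two congruent manifolds is bounded by a computable function of their triangulations. By (2), one never has to climb high in order to come down. In (3), a single modulus serves for manifolds of every volume.

Freedman writes $L\sim_r L'$ when the links $L,L'\subset S^3$ are related by $\pm1/4r$ surgeries on unknots. Their exteriors are then congruent modulo $4r$. Part (3), with the theorem of Gordon and Luecke \cite{GL} that knots are determined by their complements, gives the following.

\begin{corollary}
Let $4r\geq m_0$, and let $L$ be a hyperbolic link whose complement has no closed geodesic shorter than $C/4r$. Then no link $L'\sim_r L$ has smaller volume than $L$. Two distinct unoriented knots satisfying this hypothesis are never $\sim_r$ equivalent.
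\end{corollary}

For example, let $L_n$ be the closure of the $3$-braid $(\sigma_1\sigma_2^{-1})^n$ together with its axis. It has a diagram with $2n+6$ crossings, and its complement is an $n$-fold cover of the hyperbolic complement of $L_1$. So the corollary applies to all the $L_n$ at once when $r$ is large. Volume is at most a constant times crossing number. Hence no sequence of Freedman's moves, however long, reduces the crossing number of $L_n$ by more than a fixed factor.

Parts (1) and (2) concern congruence, which may pass through links in other manifolds. We do not prove them for the finer relation $\sim_r$. The constant $m_0$ is very large.

\section{A Geometry Reminder}

We use geometrization and Mostow rigidity freely. The number $\vol M$ is a fixed multiple of the simplicial volume of $(M,\partial M)$, so a map of pairs $M'\to M$ of degree $D$ gives $\vol M'\geq D\vol M$ \cite{Gromov,Soma,Thurston}. By the theorem of J\o rgensen and Thurston, the set of finite sums of hyperbolic volumes is well ordered.

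Let $H$ be hyperbolic. The \emph{weight} of a slope $\alpha$ on a cusp torus is
\[ q(\alpha)=\frac{\text{area of the torus}}{(\text{length of }\alpha)^2}. \]
The weight of a closed geodesic $\gamma$ is $q(\gamma)=\text{length}(\gamma)/2\pi$. If two slopes on one torus have intersection number $\Delta\neq0$, then
\begin{equation}\label{product}
q(\alpha)\,q(\beta)\leq\Delta^{-2}.
\end{equation}
Write $H(\alpha)$ for the Dehn filling, and $d(\alpha)=\vol H-\vol H(\alpha)$ for the volume it loses.

\begin{lemma}\label{loss}
For every sufficiently small $\eps>0$, independent of $H$, we have $d(\alpha)\geq2\min(q(\alpha),\eps)$ for all slopes, and $d(\alpha)\leq11q(\alpha)$ when $q(\alpha)\leq\eps$.
\end{lemma}

\begin{proof}
Hodgson and Kerckhoff \cite[\S5]{HK2} give universal two-sided bounds for the volume lost in a generalized Dehn filling of small weight $q$, asymptotic to the Neumann--Zagier value $\pi^2q$. Unfilled cusps are a limiting case. So for small $\eps$, filling along a class $n\alpha$ of weight $q=q(\alpha)/n^2\leq\eps$ gives a hyperbolic orbifold and loses volume between $9q$ and $11q$. With $n=1$, this settles the case $q(\alpha)\leq\eps$. Otherwise take the least possible $n$, so that $q>\eps/4$. A manifold cover of the orbifold of degree $D$ maps onto $H(\alpha)$ with degree $D$. Hence $d(\alpha)\geq9\eps/4$.
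\end{proof}

Let $T_f$ be the Dehn twist about a slope $f$, and let $\Gamma$ be the normal subgroup of $SL_2(\Z)$ generated by all the $T_f^m$. Its elements are congruent to the identity modulo $m$. So distinct slopes in one $\Gamma$-orbit meet at least $m$ times, and the stabilizer of $f$ in $\Gamma$ is generated by $T_f^m$.

The quotient of $PSL_2(\Z)$ by $\Gamma$ is the $(2,3,m)$ triangle group. For $m\geq7$, the $\Gamma$-orbits of slopes are the vertices of the tessellation of the hyperbolic plane by equilateral triangles meeting $m$ at a vertex. The twist $T_f$ acts as the rotation through $2\pi/m$ about the vertex of $f$.

\begin{lemma}\label{orbit}
Let $m\geq7$. If $\alpha$ and $\beta$ lie in one $\Gamma$-orbit and each meets $f$ at most twice, then $\beta=T_f^{km}\alpha$ for some $k$.
\end{lemma}

\begin{proof}
The two intersection numbers agree up to sign modulo $m$, so they are equal. If they are $0$, then $\alpha=\beta=f$. Otherwise $\beta=T_f^j\alpha$ for some $j$. The rotation $T_f^j$ then fixes the vertex of $\alpha$, which differs from that of $f$, so $m$ divides $j$.
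\end{proof}

\section{Schwarz's Lemma Controls Dehn Filling}

We need to drill and fill any number of curves with one bound on the error. Hodgson and Kerckhoff \cite{HK1} prove hyperbolicity under a hypothesis on each slope separately, but do not then keep track of the cores. The estimates of \cite{HK2,FPS} require the sum of the weights to be small, and those of \cite{HJ} require the curves to be sparse. We therefore prove what we need. The use of tubular boundary, packing and geometric limits follows \cite{HK1,HK2}. Schwarz's lemma replaces their harmonic deformation theory.

\begin{proposition}\label{uniform}
For every sufficiently small absolute constant $\eps>0$ the following holds. Let $N$ be hyperbolic, and let $M$ be obtained by filling any number of its cusps along slopes $\alpha_j$, with cores $\gamma_j$. Assume that either
\begin{enumerate}
\item[(i)] $q(\alpha_j)\leq\eps$ for each $j$, or
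\item[(ii)] $M$ is hyperbolic and each $\gamma_j$ is a geodesic with $q(\gamma_j)\leq\eps$.
\end{enumerate}
Then $M$ is hyperbolic, the link of cores is isotopic to a geodesic link, and $q(\gamma_j)$ and $q(\alpha_j)$ differ by a factor of at most $2$. So do the weights, in $M$ and in $N$, of any slope on an unfilled cusp.
\end{proposition}

By the Margulis lemma, closed geodesics of weight at most $\eps$ have disjoint embedded tubes of radius $2$. The complement of any set of them is hyperbolic \cite[Lemma 3.8]{HK1}. So (ii) applies whenever we drill such a set.

For $u\in\C$, consider the map
\[ (\zeta,t)\longmapsto\Big(\frac{e^{u\zeta}-1}{u},\ t\,|e^{u\zeta}|\Big) \]
from $\C\times(0,\infty)$ to upper half-space, read as the identity when $u=0$. It pulls back the hyperbolic metric to a metric invariant under translations of $\zeta$. For $\tau$ in the upper half-plane, let $E(\tau,u)$ be the quotient by $\Z+\tau\Z$. An \emph{end} is a subset $\{t\geq t_0\}$ of $E(\tau,u)$.

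If $u=0$, an end is a cusp of shape $\tau$, and we say that its radius is infinite. Otherwise it is a tube about a missing axis, with metric $d\rho^2+\sinh^2\!\rho\,d\theta^2+\cosh^2\!\rho\,dh^2$. Its radius $R$ is given by $\sinh R=1/(|u|t_0)$, and a lattice element $c$ has complex length $uc$. Put
\[ A=|u|^2\im\tau. \]
An end has volume $\im\tau/2t_0^2$, which for a tube equals $\frac12A\sinh^2R$. Its boundary is a flat torus whose area is $2\coth R$ times this volume.

Fix a hyperbolic $N$ with $k$ cusps and suitably oriented bases $\mu_j,\lambda_j$ of the boundary tori. A \emph{deep structure} is a hyperbolic metric on the interior of $N$, usually incomplete, with the following property. The boundary tori have disjoint neighborhoods isometric to ends of radius at least $2$ in models $E(\tau_j,u_j)$, with $\mu_j,\lambda_j$ corresponding to $1,\tau_j$.

In each tube, replace $\sinh\rho$ and $\cosh\rho$ for $\rho\leq1$ by fixed positive, increasing, strictly convex functions on $(-\infty,1]$ which are exponential near $-\infty$. This \emph{auxiliary metric} is complete and has finite volume. Its curvature lies between two absolute negative constants, and the ends lift to strictly convex horoballs.

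\begin{lemma}\label{pack}
Suppose the ends have radius at least $2$ and disjoint embedded interiors, and that one of them, $U$, touches itself or another. Then every essential loop on $\partial U$ has length at least $1/4$, and the volume of $U$ exceeds $1/40$.
\end{lemma}

\begin{proof}
In the universal cover of the auxiliary metric, a lift $\widetilde U$ of $U$ touches a different lift $\widetilde U'$ of some end, at a single point $p$. Let $p'\in\widetilde U'$ lie at distance $1/2$ from $p$ along the common normal. Suppose a nontrivial deck transformation $g$ preserves $\widetilde U$ and moves $p$ less than $1/4$ along $\partial\widetilde U$.

The metric is hyperbolic between $\partial\widetilde U$ and the parallel surface through $p'$, and pushing out to that surface multiplies lengths by less than $2$. So $gp'$ is within less than $1/2$ of $p'$, and is interior to both $\widetilde U'$ and $g\widetilde U'$. Hence $g$ preserves $\widetilde U'$ and fixes $p$, which is absurd. The flat torus $\partial U$ therefore has area at least $\sqrt3/32$, and $\frac{\sqrt3}{64}\tanh2>\frac1{40}$.
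\end{proof}

Suppose that every $A_j\leq10^{-4}$. Shrinking the ends and then enlarging them one at a time, we see that \emph{the ends of volume $1/40$ are embedded and disjoint}. The ends of volume $1/100$ have radius greater than $3$.

Choose any points $\tau_j^0$ in the upper half-plane, and put
\begin{equation}\label{w}
w_j=\frac{u_j(\tau_j-\overline{\tau_j^0})}{\sqrt{\im\tau_j^0}},\qquad\text{so that}\qquad
|w_j|^2=4A_j\cosh^2\big(\tfrac12\operatorname{dist}(\tau_j,\tau_j^0)\big).
\end{equation}
The point of this coordinate is that small $w_j$ forces small $A_j$, wherever $\tau_j$ may be. Let $\delta=1/50$. Let $X$ be the set of deep structures with all $|w_j|<\delta$, two being identified if they have conjugate holonomy and the same parameters $\tau_j,u_j$. On $X$ we have $A_j<10^{-4}$.

\begin{lemma}\label{polydisc}
The map $w=(w_1,\dots,w_k)$ is a bijection from $X$ to the polydisc of radius $\delta$, and each $\tau_j$ is a holomorphic function of $w$.
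\end{lemma}

\begin{proof}
\emph{The complex structure.} The holonomy of a deep structure preserves no set of one or two points at infinity. Otherwise, on a cover of degree at most $2$, the gradient of a Busemann function would be a unit vector field of divergence $2$. Every compact core would then have volume at most half its boundary area, but these areas tend to $0$ along the ends. Also, each peripheral group has a loxodromic or parabolic image element, because $\tau_j$ is not real.

Consider representations $\pi_1N\to PSL_2(\C)$ which preserve no set of one or two points, and for which each peripheral image has an element of order greater than $2$. Let $\mathcal R$ be the space of conjugacy classes of such a representation together with a fixed point $\xi_j$ of each peripheral group. It maps with finite fibers to the affine character variety. A deep structure gives a point of $\mathcal R$, where $\xi_j$ is the point $\infty$ of the model.

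Every component of $\mathcal R$ through such a point has dimension at least $k$. Without the $\xi_j$ this is Thurston's dimension bound (\cite[Theorem 5.6]{Thurston}, \cite[Proposition 3.2.1]{CS}), and each $\xi_j$ adds one unknown and one equation.

At a nearby point of $\mathcal R$, normalize $\xi_j=\infty$. Then $\mu_j$ and $\lambda_j$ act as $z\mapsto e^uz+a$ and $z\mapsto e^vz+b$, with $(u,v)$ near $(u_j,u_j\tau_j)$. If $u_j\neq0$, set $\tau=v/u$. If $u_j=0$, set $\tau=b\varphi(u)/(a\varphi(v))$, where $\varphi(u)=(e^u-1)/u$; commutativity again gives $v=\tau u$. In both cases $(\tau,u)$ varies holomorphically, and the peripheral representation is conjugate to that of $E(\tau,u)$.

By the Ehresmann--Thurston principle, the new holonomy comes from a small deformation of the metric on a compact core. By the uniqueness part of that principle, applied to a collar, the deformed metric matches the new model ends, which we attach. Thus $X$, topologized by holonomy and parameters, is a complex space locally isomorphic to $\mathcal R$, and $w$ and the $\tau_j$ are holomorphic on it.

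\emph{Properness.} Take a sequence in $X$ whose images stay in a compact subset of the polydisc, and consider the auxiliary metrics. Their volumes are bounded by a multiple of the simplicial volume of $N$ \cite[\S0.3]{Gromov}.

Their closed geodesics have lengths bounded below. Otherwise, as in the J\o rgensen--Thurston theorem, a subsequence would converge to a complete negatively curved manifold $N_\infty$ of finite volume. The manifold $N$ would be obtained by filling at least one cusp of $N_\infty$, along slopes tending to infinity. But $N_\infty$ is hyperbolic by geometrization. By Thurston's Dehn surgery theorem, the complete structure on $N$ would then have arbitrarily short geodesics.

Next, enlarge any one end until it makes contact. Its boundary has bounded area and, by Lemma \ref{pack}, no short loop. So each lattice $\Z+\tau_j\Z$ stays in a compact set of similarity classes, and the boundaries of the ends of volume $1/100$ have bounded geometry. A parabolic element moves points outside its horoball at least as far as it moves their nearest points on the boundary. Hence the injectivity radius is bounded below on the complement of these ends. By the volume bound, this complement has bounded diameter.

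Pass to a subsequence on which these compact hyperbolic manifolds converge smoothly, together with their model collars. By Mostow rigidity there are only finitely many homotopy classes of homeomorphisms from the limit to $N$. So along a further subsequence the holonomies and parameters converge too. Attaching the model ends gives a limit in $X$.

\emph{The degree.} The fibers of $w$ are compact analytic sets which map with discrete fibers to an affine variety, so they are finite. As every component of $X$ has dimension at least $k$, the proper map $w$ is a finite branched covering of the polydisc. The fiber over $0$ consists of complete structures, so it is a single point by Mostow rigidity. Near this point $u_1,\dots,u_k$ are holomorphic coordinates (\cite{Thurston,NZ}, \cite[Appendix B]{BP}), and hence so are $w_1,\dots,w_k$. The covering therefore has degree one, and is biholomorphic.
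\end{proof}

\begin{proof}[Proof of Proposition \ref{uniform}]
Apply the Schwarz--Pick lemma to $\tau_j$ on a complex line through $0$. It gives $\tanh\frac12\operatorname{dist}(\tau_j(w),\tau_j(0))\leq\max_i|w_i|/\delta$. In particular,
\begin{equation}\label{schwarz}
\operatorname{dist}(\tau_j(w),\tau_j(0))\leq\log2\qquad\text{when}\quad\max_i|w_i|\leq\delta/3.
\end{equation}
Here $\tau_j(0)$ is the cusp shape of the complete structure on $N$.

For a slope $\alpha=a\mu_j+b\lambda_j$, put $q_\tau(\alpha)=\im\tau/|a+b\tau|^2$. This is its weight in a cusp of shape $\tau$, and its logarithm is $1$-Lipschitz in $\tau$. If $u_j(a+b\tau_j)=\pm2\pi i$, the end completes smoothly to the filling along $\alpha$. The core is then a geodesic of weight $A_j/4\pi^2=q_{\tau_j}(\alpha)$. So it suffices to find the structure of $M$ at a point with $\max|w_i|\leq\delta/3$.

In case (ii), the metric of $M$ is a deep structure on $N$. Take its own parameters as the $\tau_j^0$. Then $|w_j|\leq4\pi\sqrt\eps$ by \eqref{w}, which is small enough.

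In case (i), take $\tau_j^0=\tau_j(0)$ and write $\alpha_j=a_j\mu_j+b_j\lambda_j$. Define $\Phi_j(w)$ by the first formula in \eqref{w}, with $\tau_j=\tau_j(w)$ and with $u_j$ replaced by $2\pi i/(a_j+b_j\tau_j(w))$. Put $\Phi_j=0$ on unfilled cusps. On the closed polydisc of radius $\delta/3$, formulas \eqref{w} and \eqref{schwarz} give
\[ |\Phi_j|^2\leq16\pi^2\cdot2\eps\cdot\tfrac98. \]
For small $\eps$, then, $\Phi$ maps this polydisc into itself. A Brouwer fixed point solves the filling equations.
\end{proof}

From now on $\eps$ is fixed, small enough for Lemma \ref{loss} and Proposition \ref{uniform}, and $m\geq m_0=20000/\eps$.

\section{Geometrization Modulo $m$}

We now organize the moves which involve no hyperbolic geometry. The result is a version modulo $m$ of the calculus of Waldhausen \cite{Waldhausen} and Neumann \cite{Neumann} for graph manifolds.

There are three kinds of \emph{pieces}. A \emph{terminal} is a collar of a numbered, parametrized boundary torus. A \emph{hyperbolic piece} is a hyperbolic manifold. A \emph{plain piece} has a Seifert fibration all of whose singular fibers have order $2$; if it is closed, we require its base orbifold to have $\chi\leq0$. Only terminals carry parametrizations.

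A plain piece with boundary is one of the following:
\begin{itemize}
\item a solid torus $V$, or a \emph{product} $T^2\times I$;
\item the twisted $I$-bundle $Q$ over the Klein bottle, which fibers over $D^2(2,2)$ and over the M\"obius band, with two fiber slopes meeting once;
\item a \emph{large} piece, with $\chi<0$ and a unique fibration up to isotopy.
\end{itemize}

An \emph{assembly} is a finite set of pieces, whose boundary tori are glued in pairs, except for the outer tori of the terminals. It \emph{presents} the connected sum of the components of the glued space. The empty assembly presents $S^3$. An isomorphism of assemblies consists of orientation-preserving homeomorphisms of the pieces which respect the parametrizations and the gluings up to isotopy.

A gluing is \emph{special} in the following cases.
\begin{enumerate}
\item[(a)] It joins a product to a different piece.
\item[(b)] Each side is $Q$ or large, and a fiber is matched with a fiber; or it joins a product to itself and preserves a slope.
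\item[(c)] It joins $V$ to a large piece, and the meridian meets the fiber at most twice.
\item[(d)] It joins $V$ to $Q$, and the meridian meets the fiber over $D^2(2,2)$ at most once.
\item[(e)] It joins two solid tori to give $S^3$.
\end{enumerate}
A \emph{reduction} carries out a special gluing. In (a) the product is absorbed, in (b) we obtain a plain piece, and in (e) we discard the sphere. In (c) and (d), if the meridian is not the fiber, the fibration extends. The result is a plain piece or a closed manifold over $S^2(2,2)$, $S^2(2,2,2)$ or $\mathbb{R}P^2(2)$. We split the first of these along a vertical torus as $V\cup V$, and the other two as $Q\cup V$. If the meridian is the fiber, the result is a connected sum of solid tori and copies of $\mathbb{R}P^3$ and $S^1\times S^2$ \cite{Heil}. We separate the summands, writing the closed ones as $V\cup V$.

Whenever we separate summands, we add as many components $S^1\times S^2=V\cup V$ as are needed to keep the presented manifold unchanged. We will not have to count them, because $H_1(\,\cdot\,;\Z/m)$ is a congruence invariant and determines their number from the rest of the data.

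Every reduction lowers, in lexicographic order, the triple consisting of the total $|\chi|$ of the plain pieces with $\chi<0$, the number of copies of $Q$, and the number of gluings. So reductions terminate. Call an assembly \emph{tight} if it has no special gluing and no solid torus glued to a hyperbolic piece.

\begin{lemma}\label{tight}
Every manifold has a tight assembly, whose hyperbolic pieces are those of its geometric decomposition. It is unique up to isomorphism, with one exception. A summand which is a torus bundle with monodromy of order $3$, $4$ or $6$ has two forms: a product glued to itself, and a plain piece with solid tori attached.
\end{lemma}

\begin{proof}
A component of a tight assembly is one of the following:
\begin{enumerate}
\item a terminal glued to a terminal or to $V$;
\item a lens space $V\cup V$, including $S^1\times S^2$ but not $S^3$;
\item a prism manifold $Q\cup V$, fibered over $S^2(2,2,n)$ with $n\geq2$;
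\item a torus bundle whose monodromy preserves no slope;
\item a closed piece;
\item any other union, in which there are no products and each $V$ is attached to a large piece as a singular fiber of order at least $3$.
\end{enumerate}
In case (6), absorb the solid tori. We obtain either a closed Seifert manifold, or the JSJ decomposition of an irreducible manifold with incompressible boundary. Indeed, each bounded Seifert part is $Q$ or has $\chi<0$, and no fibers match. In the closed Seifert case the base has a cone point of order at least $3$. It is not a sphere with at most two cone points, nor $S^2(2,2,n)$, nor $\mathbb{R}P^2(n)$, since these do not arise from a large piece.

So the components are the prime summands. Conversely, by geometrization, every prime manifold other than $S^3$ has one of these forms. Uniqueness follows from that of the prime and JSJ decompositions and the classification of Seifert manifolds (\cite[Chapter VI]{Jaco}, \cite[Chapter 2]{Hatcher}). A lens space determines its genus one splitting up to homeomorphism, a prism manifold its fibration over $S^2(2,2,n)$, and a bundle in (4) its monodromy. The Seifert parts in (6) determine their fibrations, and hence their singular fibers of order at least $3$. The only overlap between the cases consists of the flat manifolds over $S^2(3,3,3)$, $S^2(2,4,4)$ and $S^2(2,3,6)$, which occur in (4) and (6).
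\end{proof}

A \emph{kit} is an assembly in which each gluing is remembered only modulo $\Gamma$. We regard isomorphic kits as equal, and make two further identifications. Closed plain pieces are identified if they fiber over the same orbifold with Euler numbers differing by a multiple of $m$. The two forms of each flat manifold in Lemma \ref{tight} are identified. All the manifolds presented by one kit are congruent.

To \emph{reduce} a kit, choose a special gluing in one of its classes and carry out the reduction. A kit is \emph{normal} if this cannot be done. The components involved in the two identifications admit no reduction. For the flat manifolds this is because $0,\pm1\not\equiv\pm2$ for the traces, and $3,4,6\not\equiv0,\pm1,\pm2$ for the multiplicities, modulo $m$.

\begin{lemma}\label{normal}
All maximal sequences of reductions of a kit $K$ end at the same normal kit $\overline K$.
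\end{lemma}

\begin{proof}
By induction on the triple above, we may assume that each one-step reduct of $K$ has a unique normal form. We must show that these forms agree.

Suppose first that two reductions use different classes, or the same gluing. Then both are reductions of a single assembly representing $K$. Continue reducing each of the resulting assemblies until no special gluing remains. Apply Lemma \ref{tight} to the union of the non-hyperbolic pieces, with terminals in place of the cusps of the hyperbolic ones. It shows that the two results give the same kit. So the two reducts have the same normal form.

It remains to compare two special gluings $\phi,\psi$ in one class. In cases (a) and (e) they give the same kit.

Suppose they differ by $T_f^{km}$, where $f$ is the fiber being used. If the result has boundary, the twist can be pushed through the fibration onto one of its boundary tori. If the result is closed and is split in two, the twist can be pushed onto the splitting torus. If it is a closed plain piece, its Euler number changes by $km$. Each time the two kits are equal. This covers (b) when $\phi$ and $\psi$ match the same pair of fibers. By Lemma \ref{orbit} it also covers (c) and (d), where only the meridian matters.

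Finally, suppose that $\phi$ and $\psi$ match different pairs of fibers in (b). The two fibers of $Q$ lie in different $\Gamma$-orbits, so there are just two possibilities.

The first is that both sides are $Q$, with $\phi(f_1)=f_1'$ and $\psi(f_2)=f_2'$. By Lemma \ref{orbit}, $\phi(f_2)=T_{f_1'}^{km}f_2'$. Then $T_{f_1'}^{-km}\phi$ lies in the class and matches both pairs. We compare $\phi$ and $\psi$ with it.

The second is that a product is glued to itself, with monodromies $\pm T_f^a$ and $\pm T_{f'}^b$. The signs agree, by the traces modulo $m$. Also $a\equiv b\pmod m$, by the rotation angles in the triangle group. So the results are circle bundles over the same base with congruent Euler numbers.
\end{proof}

The volume of a kit is the total volume of its hyperbolic pieces. Suppose that in a normal kit $x$ a solid torus is attached to a cusp of a hyperbolic piece $H$. Its meridian is known up to $\Gamma$, and we call the slopes in this orbit \emph{admissible}.

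For an admissible $\alpha$, replace $H\cup V$ by the tight assembly of $H(\alpha)$, turning its terminals into products, and take the normal form. Call the result $x[\alpha]$. Its volume is $\vol x-d(\alpha)<\vol x$. If $H(\alpha)$ is hyperbolic, we have simply replaced $H\cup V$ by $H(\alpha)$. Define $x[\alpha,\beta]$ in the same way, by filling two different cusps at once.

Let $\G$ be the graph whose vertices are the normal kits, with two kinds of edges. A \emph{filling} goes from $x$ to $x[\alpha]$. A \emph{switch} joins $x[\alpha]$ to $x[\beta]$, for distinct admissible slopes on one cusp of $x$. For a manifold $M$, let $x(M)$ be the normal form of the kit of its tight assembly. Then $\vol x(M)=\vol M$.

\begin{lemma}\label{cascade}
Choose gluings for some of the classes of a kit $K$. Let $K'$ be obtained by replacing the resulting unions of pieces by their tight assemblies. Then a path of fillings, possibly empty, leads from $\overline K$ to $\overline{K'}$. In particular:
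\begin{enumerate}
\item such a path leads from $x[\alpha]$ to $x[\alpha,\beta]$;
\item a manifold presented by $K$ has volume at most $\vol K$;
\item $M$ and $M'$ are congruent if and only if $x(M)$ and $x(M')$ lie in one component of $\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each union comes with an assembly. Reduce it as far as possible. If a solid torus is then glued to a hyperbolic piece, replace the two by the tight assembly of the filling, and repeat. The volume drops each time, so by well-ordering we arrive at a tight assembly.

In the ambient kit, a reduction does not change the normal form, by Lemma \ref{normal}. A replacement changes it by one filling edge. To see this, note that no reduction involves a gluing between a solid torus and a hyperbolic piece. So the reductions which bring the current kit to normal form may equally well be done after the replacement. This proves the main assertion, and (1) and (2) are special cases.

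For (3), edges of $\G$ preserve the congruence class. Conversely, let $M$ and $M'$ differ by one $m$-twist. Attach a solid torus to an assembly of the exterior of the surgery curve. This gives one kit $K$ which presents both manifolds. Paths of fillings lead from $\overline K$ to $x(M)$ and to $x(M')$.
\end{proof}

\section{Peak Reduction Implies Theorem A}\label{peaks}

By a geodesic in a vertex $y$ we mean a closed geodesic in one of its hyperbolic pieces. If $\Sigma$ is a set of geodesics of weight at most $\eps$, let $y\setminus\Sigma$ be the vertex obtained by making their tubes into separate solid tori.

Consider a switch with $y=x[\alpha]$ and $\vol x[\beta]\leq\vol y$. The two slopes meet at least $m$ times, so by \eqref{product} one of them has weight at most $1/m$. Since $d(\alpha)\leq d(\beta)$, Lemma \ref{loss} gives $d(\alpha)\leq11/m$, and then $q(\alpha)\leq6/m$. Proposition \ref{uniform} now gives:
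\begin{equation}\label{short}
\begin{gathered}
\text{a switch from $y$ which does not raise the volume has $x=y\setminus\gamma$,}\\
\text{where $q(\gamma)\leq12/m$ and $\vol x\leq\vol y+11/m$.}
\end{gathered}
\end{equation}

Call an edge from $y$ \emph{steep} if it is a filling of $y$, or if it is a switch at a geodesic $\gamma$ of weight at most $\eps$ to a slope with $q(\beta)>300/m$ in $y\setminus\gamma$. In the second case the meridian of $\gamma$ has weight less than $1/(300m)$. So $\gamma$ is shorter than $1/m$, and by Lemma \ref{loss} the switch lowers the volume.

A vertex with no steep edge is \emph{minimal}. By well-ordering, following steep edges from any vertex leads to a minimal one.

\begin{lemma}\label{peak}
Let $v=\vol y$. Suppose a steep edge leads from $y$ to $y_1$, and another edge joins $y$ to a vertex $y_2$ with $\vol y_2\leq v$. Then $y_1$ and $y_2$ are joined by a path all of whose vertices, except possibly $y_2$, have volume less than $v$.
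\end{lemma}

\begin{proof}
Call a vertex \emph{low} if its volume is less than $v$. We first observe:
\begin{quote}
$(*)$ Let $\vol x\leq v+275/m$. Let $\sigma$ be admissible on one cusp of $x$, and $\alpha,\beta$ admissible on another. Then $x[\sigma,\alpha]$ and $x[\sigma,\beta]$ are equal, adjacent, or joined by a path of low vertices.
\end{quote}
If $x[\sigma]$ is low, use Lemma \ref{cascade}(1). Otherwise $d(\sigma)\leq275/m$, so $q(\sigma)\leq\eps$ and the filling along $\sigma$ is hyperbolic. The two vertices are then equal or are the ends of a switch.

\emph{Two fillings.} If they are on one cusp, their ends are equal or joined by a switch. If they are on different cusps, Lemma \ref{cascade}(1) joins both ends to the double filling through low vertices.

\emph{A filling and a switch,} in either order. Let the filling be along $\sigma$. By \eqref{short}, the switch is at a geodesic $\gamma$, from the meridian $\alpha$ to a slope $\beta$ of $x=y\setminus\gamma$. The two ends are $x[\sigma,\alpha]$ and $x[\beta]$. Fillings lead from $x[\beta]$ to $x[\sigma,\beta]$, and all vertices after the first are low. The vertex $x[\sigma,\beta]$ is itself low: if $\vol x[\beta]=v$, then $d(\beta)\leq11/m$, the filling along $\beta$ is hyperbolic, and filling $\sigma$ lowers its volume. Now apply $(*)$.

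\emph{Two switches.} If they are at the same geodesic, their ends are equal or adjacent. Otherwise let $x=y\setminus(\gamma_1\cup\gamma_2)$, with meridians $\alpha_1,\alpha_2$, so that $y_1=x[\beta_1,\alpha_2]$ and $y_2=x[\alpha_1,\beta_2]$. By \eqref{short} and Proposition \ref{uniform}, both meridians have weight at most $24/m$ in $x$. Filling first $\alpha_1$ and then $\alpha_2$, we get
\[ \vol x\leq v+264/m+11/m. \]
The first switch is steep, so $q(\beta_1)>150/m$ in $x$, and $d(\beta_1)>300/m$. Thus $x[\beta_1]$ is low. Fillings lead from it to $y_1$ and to $x[\beta_1,\beta_2]$. Finally $(*)$, with $\sigma=\beta_2$, joins $x[\beta_1,\beta_2]$ to $y_2$.
\end{proof}

It remains to understand the nearly level ground around a minimal vertex $x$. For $B=300$ or $4800$, let $\Sigma$ be the set of all geodesics of $x$ of weight at most $B/m$, and put $\widehat x=x\setminus\Sigma$. The \emph{plateau} $P_B(x)$ is the set of vertices obtained by filling all the new cusps of $\widehat x$ along admissible slopes.

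\begin{lemma}\label{plateau}
Let $y\in P_B(x)$. The fillings which produce $y$ are hyperbolic, and their cores are geodesics of weight at most $4B/m$. The vertex $y$ has no admissible slopes, and each of its geodesics of weight at most $B/4m$ is one of the cores.
\end{lemma}

\begin{proof}
Since $x$ is minimal, it has no admissible slopes. So those of $\widehat x$ lie on the new cusps, and $y$ has none once the fillings are known to be hyperbolic.

Each meridian $\alpha_j$ of a geodesic $\gamma_j\in\Sigma$ has weight at most $2B/m$ in $\widehat x$. Any other admissible slope on that cusp has weight at most $300/m$ in $x\setminus\gamma_j$, by minimality. It therefore has weight at most $600/m\leq2B/m$ in $\widehat x$. Proposition \ref{uniform} gives the first assertion.

Suppose $\gamma$ is a geodesic of $y$, not a core, with $q(\gamma)\leq B/4m$. Drill $\gamma$ and all the cores. In the result, the meridian $\mu$ of $\gamma$ has weight at most $B/2m$. Filling $\mu$ gives $\widehat x$, so the $\alpha_j$ have weight at most $4B/m$ before this filling. Now fill $\mu$ and all the $\alpha_j$ at once. We recover $x$, and the cores are distinct geodesics. Those of the $\alpha_j$ form $\Sigma$, and that of $\mu$ has weight at most $B/m$. This contradicts the definition of $\Sigma$.
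\end{proof}

By \eqref{short} and Lemma \ref{plateau}, an edge from a vertex of $P_B(x)$ which does not raise the volume is a switch at a core. So it stays in $P_B(x)$. We can now state the classification.

\begin{second_theorem}
Let $x$ be a minimal vertex and $P=P_{4800}(x)$. From every vertex in the component of $x$, a path along which the volume strictly decreases leads into $P$. Every minimal vertex in this component lies in $P$.
\end{second_theorem}

\begin{proof}
Let $\mathcal B$ be the set of vertices which have such a path, possibly of length zero.

We first show that a minimal vertex $y\in\mathcal B$ lies in $P$. Let $y=z_0,z_1,\dots,z_s\in P$ be a descending path. It stays in $P_{300}(y)$. So each $z_i$ is obtained from $z_{i+1}$ by a switch at a geodesic of $z_{i+1}$ of weight at most $1200/m$. If $z_{i+1}\in P$, Lemma \ref{plateau} with $B=4800$ shows that this geodesic is a core for $P$, and hence that $z_i\in P$. Working backwards, $y\in P$.

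It remains to show that if $y\in\mathcal B$ is adjacent to $y'$, then $y'\in\mathcal B$. We use induction on $v=\max(\vol y,\vol y')$, which ranges over a well-ordered set. If $\vol y'>\vol y$, the claim holds by definition. So assume $\vol y'\leq\vol y=v$. If $y\in P$, then $y'\in P$.

Otherwise $y$ has a neighbor $y''\in\mathcal B$ of smaller volume. Also $y$ is not minimal, so a steep edge leads from it to some $y_1$. Lemma \ref{peak} joins $y''$ to $y_1$, and $y_1$ to $y'$, through vertices of volume less than $v$, except possibly $y'$ itself. By induction all these lower vertices lie in $\mathcal B$. If $\vol y'<v$, this includes $y'$. If $\vol y'=v$, then $y'$ has a lower neighbor in $\mathcal B$, and again $y'\in\mathcal B$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $C=880\cdot4800$.

(3) The vertex $x=x(M)$ has no admissible slopes and no geodesic of weight at most $4800/m$. So it is minimal, and $P=\{x\}$. By Lemma \ref{cascade}(3) and Theorem B, either $x(M')=x$, or $x(M')$ has larger volume and is not minimal. Suppose $M'$ is hyperbolic, so that $x(M')$ consists of $M'$ and its terminals. In the first case $M'$ is isometric to $M$. In the second, a steep edge from $x(M')$ must be a switch, and its geodesic is shorter than $1/m$.

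(2) Drilling a set of geodesics of weight at most $B/m$, where $B\leq4800$, multiplies the volume by at most $1+880B/m$. Indeed, each one adds at most $22B/m$, by Proposition \ref{uniform} and Lemma \ref{loss}, and they have disjoint tubes of volume $1/40$.

Follow steep edges from $x(M)$ and $x(M')$ to minimal vertices $x$ and $x'$. By Theorem B, $x'$ is a filling of $\widehat x$. We thus get a chain of kits from $M$ to $M'$. It consists of the vertices on the two descending paths, the once-drilled vertices for their switches, the intermediate kits in their reductions, and $\widehat x$. Each has volume at most $(1+C/m)\max(\vol M,\vol M')$. Consecutive kits present a common manifold. Any two manifolds presented by one kit are joined by $m$-twists through manifolds presented by that kit. Lemma \ref{cascade}(2) bounds the volumes of all of these.

(1) We use the standard algorithms which compute the geometric decomposition of a triangulated manifold, with its Seifert invariants and gluing maps \cite{Matveev,Kuperberg}. For a hyperbolic piece, one can compute the structure in algebraic numbers, the isometries to another such piece, and the closed geodesics up to a given length with their exteriors \cite{Manning,HW,Kuperberg}. In particular, tight assemblies are computable, and weights of slopes are computable algebraic numbers.

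The group $SL_2(\Z)/\Gamma$ is a finite central extension of a cocompact Fuchsian group, so its word and conjugacy problems are solvable. Hence we can decide whether two slopes lie in one $\Gamma$-orbit. We can also decide whether a class contains a special gluing. Modulo $\Gamma$ there are finitely many possibilities to test, or, for a product glued to itself, finitely many conjugacy classes $\pm T_f^a$. So normal forms are computable.

Equality of normal kits is decidable. For bounded pieces other than products, homeomorphisms induce only finitely many boundary maps modulo $\Gamma$, and these can be listed. Hyperbolic pieces have finitely many isometries. For plain pieces, the only infinite families of boundary maps come from twists along the fiber, or along the meridian of $V$, and these matter only modulo $m$. A product occurs only glued to itself, where equality is a conjugacy problem. A closed plain piece is described by its base and its Euler number modulo $m$, subject to a single coincidence, the flat manifold which fibers over both $S^2(2,2,2,2)$ and the Klein bottle. The other flat identifications form a finite list.

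For any vertex, we can compute a finite list of geodesics which contains all those of weight at most $19200/m$ and none of weight greater than $20000/m$. Each has only finitely many slopes of weight greater than $300/m$. So we can find a steep edge or verify that there is none.

Now, given $M$ and $M'$, follow steep edges from $x(M)$ and $x(M')$ until minimal vertices $x$ and $x'$ are reached. Test whether
\[ x\setminus\Sigma=x'\setminus\Sigma' \]
for some subsets $\Sigma,\Sigma'$ of their two lists. If so, $M$ and $M'$ are congruent. Conversely, if they are congruent, Theorem B and Lemma \ref{plateau} provide such subsets.
\end{proof}

\section{Conclusion}

For a large modulus, the geometric decomposition survives congruence. Gluings are read in a triangle group, and each class has a hyperbolic core which is well defined up to surgeries on its very short geodesics. Greedy descent in volume always finds this core. Three questions remain open: what happens for small moduli, such as Freedman's $r=5$; whether the relation $\sim_r$, confined to unknots in $S^3$, is decidable; and how efficient the algorithm can be made. The last of these is where complexity axioms may yet have something to say.

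\end{document}
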